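# Short Floer bars and a variational principle for topological entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the number of bars longer than $\epsilon$ in the Floer barcode of the $k$-th iterate of a smooth Hamiltonian diffeomorphism $\varphi$. We bound it by $C_\eta\,\epsilon^{-\eta}\,2^{(h_{\rm top}(\varphi)+\eta)k}$ for every $\eta>0$. Hence the inequality between sequential barcode entropy and topological entropy, due to Çineli, Ginzburg and Gürel, extends from subexponential thresholds to all exponential ones. It fails for every other threshold. Conversely, in every dimension the topological entropy is the maximum of the relative sequential barcode entropy over any Hamiltonian isotopy class of monotone Lagrangians. In dimensions at least six this is false for ordinary barcode entropy, so the two relative barcode entropies differ.

## 1. Introduction

This paper concerns two questions about the Floer barcodes of the iterates of a Hamiltonian diffeomorphism $\varphi$. How short may the bars be if their number is still to be controlled by the topological entropy? And how much of the entropy do the bars record?

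Barcode entropy $\hbar$ was introduced by Çineli, Ginzburg and Gürel in [CGG1]. It is the exponential growth rate of the number of bars longer than a small fixed $\epsilon$, either for $\varphi^k$ or for a pair of Lagrangians $(L,\varphi^k(L'))$, and it does not exceed $h_{\rm top}(\varphi)$. In [CGG2] the same authors let the threshold $\epsilon_k$ decay subexponentially. Their main theorem is that the resulting sequential barcode entropy $\hat\hbar$ is still at most $h_{\rm top}(\varphi)$. For $\epsilon_k=2^{-\lambda k}$ their argument gives $h_{\rm top}(\varphi)+d\lambda$, where $d$ is the dimension of a Euclidean space into which $L$ immerses. For fixed thresholds, a refinement in terms of metric entropy is proved in [CGG3]. See [CGGM] for a survey.

We remove the term $d\lambda$ by proving one estimate valid at all scales, and we show that exponential decay is the exact limit of validity. It follows that total persistence of every positive order grows at a rate at most $h_{\rm top}(\varphi)$, which answers a question from [CGG2].

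The known lower bounds in terms of dynamics come from hyperbolic sets. In the absolute case this is [CGG1, Thm. B]. The relative version is due to Meiwes [Me], who deduced that on surfaces $h_{\rm top}(\varphi)=\sup_{L,L'}\hbar(\varphi;L,L')$. He asked whether in higher dimensions positive entropy is at least detected by some pair of Lagrangians. Absolute barcode entropy, sequential or not, can miss the entropy altogether, by an example of Çineli [Ci].

We prove a lower bound by the entropy of an arbitrary ergodic measure, with no hyperbolicity assumption. It turns the main inequality of [CGG2] into an identity in every dimension:
$$h_{\rm top}(\varphi)=\max_L\hat\hbar(\varphi;L,L).$$
Shrinking thresholds are necessary here. In dimensions at least six we construct maps for which $\sup_{L,L'}\hbar(\varphi;L,L')$ is an arbitrarily small fraction of $h_{\rm top}(\varphi)>0$. Thus Meiwes's identity fails in these dimensions, and the equality $\hat\hbar=\hbar$, raised as a possibility in [CGG2], is false for the relative invariants.

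Three questions remain unsettled: whether the *absolute* invariants $\hat\hbar(\varphi)$ and $\hbar(\varphi)$ agree, whether Meiwes's identity holds in dimension four, and whether $\sup_{L,L'}\hbar(\varphi;L,L')$ can vanish when $h_{\rm top}(\varphi)>0$.

## 2. Definitions and results

### 2.1. Barcodes and barcode entropy

We follow the conventions of [CGG1, CGG2]. The symplectic manifold $M^{2n}$ is closed and connected, and maps are $C^\infty$. Lagrangians are closed and monotone with minimal Maslov number at least two, and the two members of a pair $(L,L')$ are Hamiltonian isotopic. Floer complexes are taken over the universal Novikov field of $\mathbb F_2$ and include all homotopy classes. Logarithms are to base 2, and $\log^+0=0$.

For a transverse pair, $b_\epsilon(L,L')$ is the number of bars longer than $\epsilon$, infinite bars included; see [UZ]. In general, it is the lower limit of this number over small transverse Hamiltonian perturbations. When $M$ is monotone, we set
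$$b_\epsilon(\varphi)=b_\epsilon\big(\Delta,(\mathrm{id}\times\varphi)(\Delta)\big),$$
where $\Delta\subset M\times M$ is the diagonal. Monotonicity of $M$ is assumed whenever such absolute invariants appear.

The function $b_\epsilon$ is symmetric, and it is unchanged when one Hamiltonian diffeomorphism is applied to both arguments. We use three further facts, in which $d_H$ is the Hofer distance.

* **(B1)** If $L\pitchfork L'$, then $b_\epsilon(L,L')\le|L\cap L'|$.
* **(B2)** If $d_H(L',L'')<\delta/2$, then $b_{\epsilon+\delta}(L,L')\le b_\epsilon(L,L'')$.
* **(B3)** Let $L\pitchfork L'$ and fix a regular almost complex structure. Suppose that there are $N$ intersection points such that every non-constant Floer strip asymptotic to one of them, at either end, has energy greater than $\epsilon$. Then $b_\epsilon(L,L')\ge N/2$.

For (B1) and (B2), see [CGG2, Sect. 2.1]. Fact (B3) is [CGG1, Prop. 3.8].

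For a bounded sequence $\epsilon_k>0$, put
$$\hat\hbar_{\{\epsilon_k\}}(\varphi;L,L')=\limsup_{k\to\infty}\frac{\log^+b_{\epsilon_k}\big(L,\varphi^k(L')\big)}{k}.$$
The supremum over constant sequences is the *barcode entropy* $\hbar(\varphi;L,L')$. The supremum over *subexponential* sequences, those with $\log\epsilon_k=o(k)$, is the *sequential barcode entropy* $\hat\hbar(\varphi;L,L')$. The absolute versions are defined in the same way from $b_{\epsilon_k}(\varphi^k)$.

### 2.2. Barcode growth at all scales

**Theorem 2.1.** *For every $\eta>0$ there is $C=C(\eta,\varphi,L,L')$ such that*
$$b_\epsilon\big(L,\varphi^k(L')\big)\le C\,\epsilon^{-\eta}\,2^{(h_{\rm top}(\varphi)+\eta)k}$$
*for all $k\in\mathbb N$ and $0<\epsilon\le1$. The same holds for $b_\epsilon(\varphi^k)$. In particular, if $\log\epsilon_k=O(k)$, then*
$$\hat\hbar_{\{\epsilon_k\}}(\varphi;L,L')\le h_{\rm top}(\varphi)\quad\text{and}\quad\hat\hbar_{\{\epsilon_k\}}(\varphi)\le h_{\rm top}(\varphi).$$

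The proof takes place in a compact invariant domain, so it also covers compactly supported maps of the open manifolds allowed in [CGG2]. The condition on $\epsilon_k$ cannot be weakened.

**Theorem 2.2.** *Let $\epsilon_k>0$ be a bounded sequence for which $\log\epsilon_k$ is not $O(k)$. For every $L\subset M$ there is an autonomous Hamiltonian diffeomorphism $\varphi$ with $h_{\rm top}(\varphi)=0$ and*
$$\hat\hbar_{\{\epsilon_k\}}(\varphi;L,L)=\hat\hbar_{\{\epsilon_k\}}(\varphi)=\infty.$$

That superexponentially many bars can occur at all was noted in [CGG2], as a consequence of [As]. Theorems 2.1 and 2.2 locate the scale at which this becomes possible.

**Corollary 2.3.** *Let all iterates of $\varphi$ be non-degenerate.*

1. *For every $\alpha>0$, the sum $\sum\beta^\alpha$ over the lengths $\beta$ of the finite bars of $\varphi^k$ has exponential growth rate at most $h_{\rm top}(\varphi)$.*
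2. *If, for some $\lambda$ and all $k$, every bar of $\varphi^k$ is longer than $2^{-\lambda k}$, then $|\mathrm{Fix}(\varphi^k)|$ has exponential growth rate at most $h_{\rm top}(\varphi)$.*

*Proof.* Finite bars have length at most $k\|\varphi\|_H$ by [Us]. Hence
$$\sum\beta^\alpha\le(k\|\varphi\|_H)^\alpha\, b_1(\varphi^k)+\sum_{j\ge0}2^{-j\alpha}\,b_{2^{-j-1}}(\varphi^k).$$
Apply Theorem 2.1 with $\eta<\alpha$ and let $\eta\to0$. In the second part, $|\mathrm{Fix}(\varphi^k)|\le2b_{2^{-\lambda k}}(\varphi^k)$. ∎

In [CGG2, Sect. 3.3] the first part is proved for $\alpha\ge d$, and even finiteness of the rate is left open for smaller $\alpha$. The second part appears there with the correction term $d\lambda$.

### 2.3. The variational principle

**Theorem 2.4.** *Let $\mu$ be an ergodic $\varphi$-invariant probability measure, with entropy $h_\mu$.*

*(i) Suppose that $L_0$ meets $\operatorname{supp}\mu$ in at least two points. Then there is $L$, Hamiltonian isotopic and arbitrarily $C^\infty$-close to $L_0$, such that $\hat\hbar(\varphi;L,L)\ge h_\mu$.*

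*(ii) There are a Hamiltonian diffeomorphism $\psi$, arbitrarily $C^\infty$-close to the identity, and a subexponential sequence $\epsilon_k$ such that*
$$\limsup_{k\to\infty}\frac{\log^+b_{\epsilon_k}(\psi\varphi^k)}{k}\ge h_\mu.$$

**Corollary 2.5.** *Every Hamiltonian isotopy class of Lagrangians contains an $L$ such that, for all $\lambda>0$,*
$$\hat\hbar(\varphi;L,L)=\hat\hbar_{\{2^{-\lambda k}\}}(\varphi;L,L)=h_{\rm top}(\varphi).$$
*Likewise, there is $\psi$ arbitrarily $C^\infty$-close to the identity such that $b_{2^{-\lambda k}}(\psi\varphi^k)$ has exponential growth rate $h_{\rm top}(\varphi)$ for all $\lambda>0$.*

*Proof.* The upper bounds are Theorem 2.1. For $\psi\varphi^k$, apply it to $\mathrm{id}\times\varphi$, the graph of $\psi^{-1}$ and $\Delta$.

For the lower bounds we may assume $h_{\rm top}(\varphi)>0$. By Newhouse's theorem [Ne], $\varphi$ has an ergodic measure of maximal entropy. Its support is infinite, and any Lagrangian can be moved through two points of it by a Hamiltonian isotopy. Now use Theorem 2.4. ∎

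**Remark 2.6.** For pseudo-rotations of $\mathbb{CP}^n$, it is asked in [CGG2, Sect. 2.4] whether $\hat\hbar(\varphi;L,L')=0$ for all pairs, and it is conjectured that $h_{\rm top}(\varphi)=0$. By Corollary 2.5, these two statements are equivalent.

### 2.4. Fixed thresholds do not suffice

**Theorem 2.7.** *Let $\dim M\ge6$ and $\delta>0$. There is an autonomous Hamiltonian supported in a Darboux ball whose time-one map $\varphi$ has $h_{\rm top}(\varphi)>0$ and satisfies*
$$\hbar(\varphi)\le\delta\,h_{\rm top}(\varphi),\qquad\hbar(\varphi;L,L')\le\delta\,h_{\rm top}(\varphi)\ \text{ for all pairs }(L,L').$$

For $\delta<1$, Corollary 2.5 then gives, in every Hamiltonian isotopy class, a Lagrangian $L$ with $\hbar(\varphi;L,L)<\hat\hbar(\varphi;L,L)$.

## 3. Proofs and refinements

The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on $k$.

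### 3.1. Reparametrization

Let $Q=[0,1]^n$, and let $\|g\|_r$ be the maximum of the sup-norms of the derivatives of $g$ of orders $1,\dots,r$. We use the main local lemma of Yomdin's theory [Yo, Gr]; see [Bu] for a detailed proof of the algebraic lemma behind it.

**Lemma 3.1 (Yomdin, Gromov).** *There is $A=A(n,N,r)$ with the following property. Let $g\colon Q\to\mathbb R^N$ satisfy $\sup|D^rg|\le T$, where $T\ge1$, and let $B\subset\mathbb R^N$ be a unit ball. Then $g^{-1}(B)$ is covered by the images of at most $AT^{n/r}$ maps $\theta\colon Q\to Q$ of class $C^r$ with $\|g\circ\theta\|_r\le1$.*

The general case follows from the case $T=1$ by cutting $Q$ into $\lceil T^{1/r}\rceil^n$ cubes. The next lemma is the standard consequence from [Yo, Gr], and we recall the argument. Embed $M$ in $\mathbb R^N$ and write $h=h_{\rm top}(\varphi)$.

**Lemma 3.2.** *Given $\eta>0$ and a sufficiently large $r$, there is $C$ such that, for every $k$, the set $\varphi^k(L')$ is the union of the images of at most $C2^{(h+\eta)k}$ maps $\sigma\colon Q\to\mathbb R^N$ with $\|\sigma\|_r\le C$.*

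*Proof.* Extend $\varphi$ to a compactly supported smooth map $\Phi\colon\mathbb R^N\to\mathbb R^N$ with $|D\Phi|\le\Lambda$, where $\Lambda\ge1$. Put $f=\Phi^m$ and $f_\rho(x)=f(\rho x)/\rho$. For small $\rho$, depending on $m$ and $r$, we have $\|f_\rho\|_r\le\Lambda^m$.

If $\|\sigma\|_r\le1$, then $\|f_\rho\circ\sigma\|_r\le C_r\Lambda^m$, with $C_r$ independent of $m$. By Lemma 3.1, the part of the image of $f_\rho\circ\sigma$ in a unit ball is covered by at most $A_r\Lambda^{mn/r}$ maps $f_\rho\circ\sigma\circ\theta$ of norm at most one. Here $A_r$ is also independent of $m$.

Cover $L'/\rho$ by finitely many maps of norm at most one, and let
$$W=\{x\in M:|f^i(x)-f^i(x_0)|\le\rho\text{ for }0\le i\le j\}$$
be a Bowen ball. By induction, $f^j(W\cap L')/\rho$ is covered by at most $C(A_r\Lambda^{mn/r})^j$ maps of norm at most one with values in $f^j(L')/\rho$. The manifold $M$ is covered by $C2^{(mh+1)j}$ Bowen balls. For $k=mj$, the total number of maps therefore grows at the rate at most
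$$h+\frac nr\log\Lambda+\frac{1+\log A_r}{m}.$$
Choose $r$ large, and then $m$. For other values of $k$, compose with $\varphi^i$, $0<i<m$. ∎

### 3.2. Proof of Theorem 2.1

We use the Lagrangian tomograph of [CGG1]. In [CGG2], the intersection number is integrated over the whole tomograph, so that passing to a ball of radius $\delta$ costs a factor $\delta^{-d}$. We instead apply Lemma 3.1 at the scale $\delta$. Polynomial approximation has been used in a similar spirit to count the bars of functions; see [BPPPSS].

Identify a neighborhood of $L$ with a disc bundle in $T^*L$, and fix an embedding $(g_1,\dots,g_d)\colon L\to\mathbb R^d$. For small $s\in\mathbb R^d$, let $L_s$ be the graph of $\sum s_i\,dg_i$. Then $d_H(L,L_s)\le C|s|$. Since the $dg_i$ span every cotangent space, $L_s\pitchfork\varphi^k(L')$ for almost all $s$.

Cover $L$ by finitely many compact sets $Z$, over each of which some $n$ of the forms $dg_i$ are a basis. For each $Z$, split $s=(s',s'')\in\mathbb R^n\times\mathbb R^{d-n}$ accordingly. A point $x$ of the disc bundle over $Z$ lies on $L_s$ exactly when $s'=S_Z(x,s'')$, for a smooth map $S_Z$. Extend $S_Z$, from these $x$ and small $s''$, to a compactly supported smooth map $\mathbb R^N\times\mathbb R^{d-n}\to\mathbb R^n$.

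Take $r\ge n/\eta$ as in Lemma 3.2, and let $\sigma$ be one of the maps it provides. For fixed $s''$ and small $\delta$, the map
$$g=\frac{S_Z(\sigma(\cdot),s'')}{\sqrt n\,\delta}\colon Q\to\mathbb R^n$$
has $\|g\|_r\le C/\delta$. So the preimage of the unit ball is covered by $C\delta^{-n/r}$ maps $\theta$ with $\|g\circ\theta\|_r\le1$. By the area formula, $\int|(g\circ\theta)^{-1}(v)|\,dv\le1$ for each of them. Summing over $\theta$ and rescaling gives
$$\int_{[-\delta,\delta]^n}\big|\{u\in Q:S_Z(\sigma(u),s'')=s'\}\big|\,ds'\le C\delta^{\,n-n/r}.$$

Integrate over $s''$ and sum over $Z$ and $\sigma$. The mean of $|L_s\cap\varphi^k(L')|$ over $[-\delta,\delta]^d$ is then at most $C\delta^{-\eta}2^{(h+\eta)k}$. Choose $s$ in this cube for which the intersection is transverse and obeys the same bound. If $\delta=c\epsilon$ with $c$ small, then $d_H(L,L_s)<\epsilon/4$, and (B2) and (B1) give
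$$b_\epsilon\big(L,\varphi^k(L')\big)\le b_{\epsilon/2}\big(L_s,\varphi^k(L')\big)\le C\epsilon^{-\eta}2^{(h+\eta)k}.$$

The absolute case follows because $h_{\rm top}(\mathrm{id}\times\varphi)=h$. If $\epsilon_k\ge2^{-\lambda k}$, the growth rate is at most $h+\eta(1+\lambda)$ for every $\eta>0$, which proves the last assertion. ∎

### 3.3. A quantitative crossing energy bound

Fix a Riemannian metric. For $x\in M$, write $x_j=\varphi^j(x)$. For a sequence $\xi=(\xi_0,\dots,\xi_k)$ with $\xi_j\in T_{x_j}M$, set
$$(\mathcal D\xi)_j=\xi_j-D\varphi\,\xi_{j-1},\qquad1\le j\le k.$$
All such sequences carry the maximum norm.

A *$k$-chord* from $L'$ to $L$ is a point $x\in L'$ with $x_k\in L$. For $K\ge1$, call it *$K$-non-degenerate* if
$$\|\xi\|\le K\|\mathcal D\xi\|\quad\text{whenever }\xi_0\in TL'\text{ and }\xi_k\in TL.$$

The next proposition adapts the crossing energy argument of [GG, CGG1, Me]. The constant $K$ takes the place of uniform hyperbolicity.

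**Proposition 3.3.** *There is $c>0$, independent of $k$ and $K$, such that the existence of $N$ distinct $K$-non-degenerate $k$-chords implies*
$$b_{cK^{-8}}\big(L,\varphi^k(L')\big)\ge N/2.$$
*One $c$ serves all pairs in a $C^\infty$-neighborhood of $(L,L')$.*

*Proof.* Under any sufficiently small perturbation of $L'$, the chords persist and remain $2K$-non-degenerate. We may therefore assume that $L\pitchfork\varphi^k(L')$.

Let $H$ be a one-periodic Hamiltonian generating $\varphi$. The Floer strips of the pair correspond, with the same energy $E=\int|\partial_su|^2$, to the solutions $u\colon\mathbb R\times[0,k]\to M$ of
$$\partial_su+J_t(\partial_tu-X_H)=0,\qquad u(s,0)\in L',\quad u(s,k)\in L.$$
We take $J_t$ regular and $C^\infty$-close to a fixed almost complex structure. There is $E_0>0$ such that
$$E\le E_0\quad\Longrightarrow\quad\sup|\partial_su|\le CE^{1/4}.\tag{3.1}$$

This estimate is standard; see [MS, Ch. 4] and [Me, Sect. 3]. Below the minimal area of holomorphic spheres and discs there is no bubbling, so $du$ is uniformly bounded. Elliptic regularity then bounds the second derivatives, and the $L^2$-bound on the Lipschitz function $|\partial_su|$ gives (3.1). The argument is local in the strip. Hence the constants are independent of $k$ and stable under small changes of $J$, $L$ and $L'$.

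Let $u$ be asymptotic to a $K$-non-degenerate chord $x$, and suppose that $E\le cK^{-8}$. By (3.1) and the Floer equation,
$$d\big(u(s,j),\varphi(u(s,j-1))\big)\le CE^{1/4}.$$
Put $\rho(s)=\max_jd(u(s,j),x_j)$. When $\rho(s)$ is below a fixed small constant, write $u(s,j)=\exp_{x_j}\xi_j$. Then $\|\mathcal D\xi\|\le C(E^{1/4}+\rho(s)^2)$, and $\xi_0$ and $\xi_k$ lie within $C\rho(s)^2$ of $TL'$ and $TL$. Non-degeneracy gives
$$\rho(s)\le C_1K\big(E^{1/4}+\rho(s)^2\big).$$
Enlarging $C_1$ if necessary, we obtain
$$\rho(s)\le\frac1{2C_1K}\quad\Longrightarrow\quad\rho(s)\le2C_1KE^{1/4}\le\frac{2C_1c^{1/4}}{K}.\tag{3.2}$$

For small $c$, the bound on the right is strictly smaller than the one on the left. The function $\rho$ is continuous and tends to zero at one end, so the bound on the right holds for all $s$. The chord at the other end satisfies (3.2) with $E$ replaced by zero, and so it is $x$.

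Moreover, $u(s,t)$ is within $Cc^{1/4}$ of $\varphi^t_H(x)$ everywhere. For small $c$, the strip is therefore homotopic to the stationary one, through strips with the same boundary and asymptotic conditions. Thus $E=0$, and (B3) applies. ∎

### 3.4. Proof of Theorem 2.4

As in Katok's construction of horseshoes [Ka], we select many separated orbit segments with nearly the same endpoints. Zero Lyapunov exponents prevent us from closing them up. Instead, we move the boundary condition so that they are shadowed by non-degenerate chords.

Call $x$ *$(k,K)$-tame* if there are $D\varphi$-invariant splittings $T_{x_j}M=E_j^-\oplus E_j^+$, $0\le j\le k$, whose projections $P_j^\pm$ satisfy
$$\|D\varphi^{j-l}P_l^-\|\le K,\qquad\|D\varphi^{l-j}P_j^+\|\le K\qquad(0\le l\le j\le k).$$

**Lemma 3.4.** *For $\mu$-almost every $x$ and every $\nu>0$, the point $x$ is $(k,2^{\nu k})$-tame for all large $k$.*

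*Proof.* Let $E^-$ be the sum of the Oseledets spaces with exponents $\lambda_i\le0$, and let $E^+$ be the sum of the others. By the Oseledets theorem, for each $\nu'>0$ there is $C=C(x,\nu')$ such that
$$C^{-1}2^{(\lambda_i-\nu')j}|v|\le|D\varphi^jv|\le C2^{(\lambda_i+\nu')j}|v|$$
for $j\ge0$ and $v$ in the $i$-th space at $x$, and such that the Oseledets projections at $x_j$ have norm at most $C2^{\nu'j}$. So $x$ is $(k,2nC^32^{3\nu'k})$-tame. Take $\nu'<\nu/3$. ∎

Tameness has two consequences. First, if $\mathcal D\xi=0$, then $\xi_j=D\varphi^jP_0^-\xi_0+D\varphi^{j-k}P_k^+\xi_k$, and so
$$\|\xi\|\le K(|\xi_0|+|\xi_k|).\tag{3.3}$$
Second, for any $e=(e_1,\dots,e_k)$, the sequence
$$\zeta_j=\sum_{l\le j}D\varphi^{j-l}P_l^-e_l-\sum_{l>j}D\varphi^{j-l}P_l^+e_l$$
satisfies
$$\mathcal D\zeta=e,\qquad\|\zeta\|\le kK\|e\|.\tag{3.4}$$

We treat both parts of the theorem together, using a boundary condition $Y\subset M\times M$. Let $S=\operatorname{supp}\mu$.

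* In case (i), $Y=L\times L$ and $b_\epsilon^k(Y)=b_\epsilon(L,\varphi^k(L))$. A perturbation of $Y$ means a Hamiltonian perturbation of $L$.
* In case (ii), $Y$ is the graph of a Hamiltonian diffeomorphism $\chi$, and $b^k_\epsilon(Y)=b_\epsilon(\chi^{-1}\varphi^k)$. A perturbation of $Y$ means a Hamiltonian perturbation of $\chi$.

Call $Y$ *anchored* if it contains a point $(p',p)\in S\times S$, with $p'\ne p$ in case (i).

**Proposition 3.5.** *Let $Y$ be anchored, $\eta>0$ and $k_0\in\mathbb N$. There are an anchored perturbation $\tilde Y$, generated by an arbitrarily $C^\infty$-small Hamiltonian, and $k\ge k_0$, such that*
$$b^k_{2^{-\eta k}}(\tilde Y)\ge2^{(h_\mu-\eta)k}.$$

*Proof.* **Step 1: a finite supply of tangent planes.** Choose Darboux charts centered at $p'$ and $p$ in which $Y$ is linear. In case (i), take disjoint charts in which $L=\mathbb R^n$. In case (ii), take charts related by $\chi$.

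Call a subspace $V\subset\mathbb R^{2n}\times\mathbb R^{2n}$ *admissible* if it is a product $\Lambda'\times\Lambda$ of Lagrangian planes near $\mathbb R^n$ in case (i), or the graph of a symplectic matrix near the identity in case (ii). Let $O'\ni p'$ and $O\ni p$ be small balls.

For $(a',a)\in O'\times O$ and admissible $V$, cutting off Hamiltonians of degree at most two gives a perturbation of $Y$ which coincides with $(a',a)+V$ on a fixed neighborhood of the closure of $O'\times O$. We fix $O'$, $O$ and the meaning of "near" so that all these perturbations are as small as required, and so that Proposition 3.3 holds for them with one constant.

Every Lagrangian plane $\Gamma\subset(\mathbb R^{2n}\times\mathbb R^{2n},-\omega\oplus\omega)$ is transverse to some admissible $V$. In case (ii), this holds because the admissible planes form an open subset of the Lagrangian Grassmannian. In case (i), first choose $\Lambda'$ to meet the isotropic space $\{v:(v,0)\in\Gamma\}$ trivially. Then choose $\Lambda$ to meet the isotropic space
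$$\{w:(v,w)\in\Gamma\text{ for some }v\in\Lambda'\}$$
trivially.

By compactness of the Grassmannian, there are finitely many admissible planes such that for every $\Gamma$ one of them satisfies
$$|v|+|w|\le C|\pi_V(v,w)|\quad\text{for all }(v,w)\in\Gamma.\tag{3.5}$$
Here $\pi_V$ is the orthogonal projection to $V^\perp$.

**Step 2: selecting orbits.** Put $\nu=\eta/(32n+2)$ and $K=2^{\nu k}$. By ergodicity,
$$\limsup_k\mu\big(O'\cap\varphi^{-k}(O)\big)\ge\mu(O')\mu(O)>0.$$
By Lemma 3.4, for infinitely many $k$ the $(k,K)$-tame points of $S\cap O'\cap\varphi^{-k}(O)$ include a set of measure at least $c$.

Katok's entropy formula [Ka, Thm. 1.1] provides $\rho>0$ such that, for large $k$, a set of measure at least $c$ cannot be covered by fewer than $2^{(h_\mu-\nu)k}$ Bowen balls of length $k$ and radius $\rho$. So our set contains that many $(k,\rho)$-separated points.

Divide each of $O'$ and $O$ into at most $CK^{16n}$ cells of diameter at most $K^{-8}$. Sort the points $x$ by the cell of $x$, the cell of $x_k$, and a plane $V$ satisfying (3.5) for the graph of $D\varphi^k(x)$. One class $X$ has
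$$|X|\ge c\,K^{-32n}\,2^{(h_\mu-\nu)k}.$$
Pick $a'\in X$ and put $a=\varphi^k(a')$. Let $\tilde Y$ be the perturbation from Step 1 for $(a',a)$ and the plane $V$ of this class. It is anchored at $(a',a)$.

**Step 3: shadowing.** For $x\in X$, define a map $\mathcal F$ on small sequences $\xi$ along the orbit of $x$. Its components are
$$\xi_j-\exp_{x_j}^{-1}\varphi(\exp_{x_{j-1}}\xi_{j-1})\quad(1\le j\le k)$$
and, in the charts,
$$\pi_V\big((\exp_{x_0}\xi_0,\exp_{x_k}\xi_k)-(a',a)\big).$$
The source and target both have dimension $2n(k+1)$. We have $\|\mathcal F(0)\|\le CK^{-8}$. Also $\|D^2\mathcal F\|\le C$, since each component involves only two of the $\xi_j$.

The linearization is $D\mathcal F(0)\xi=(\mathcal D\xi,\pi_V(\xi_0,\xi_k))$. Given $\xi$, take $\zeta$ from (3.4) with $e=\mathcal D\xi$. Applying (3.3) and (3.5) to $\xi-\zeta$ gives
$$\|\xi\|\le CkK^2\|D\mathcal F(0)\xi\|.$$
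Hence $D\mathcal F(0)$ is invertible, and its inverse has norm at most $K^3$ for large $k$.

It follows that $\xi\mapsto\xi-D\mathcal F(0)^{-1}\mathcal F(\xi)$ is a contraction of the ball $\|\xi\|\le K^{-4}$ into itself. Its fixed point is a zero of $\mathcal F$, at which $\|D\mathcal F^{-1}\|\le2K^3$. This zero is an orbit $y_0,\dots,y_k$ with $(y_0,y_k)\in\tilde Y$ and $d(y_j,x_j)\le K^{-4}$. Along this orbit,
$$\|\xi\|\le CK^3\big(\|\mathcal D\xi\|+\operatorname{dist}((\xi_0,\xi_k),T\tilde Y)\big).\tag{3.6}$$
Distinct points of $X$ give distinct orbits once $2K^{-4}<\rho$.

**Step 4: counting bars.** In case (i), (3.6) shows that $y_0$ is a $K^4$-non-degenerate chord for large $k$.

In case (ii), $(y_0,y_0)$ is a chord of $\mathrm{id}\times\varphi$ from $\Delta$ to $\tilde Y$. Consider a sequence $(\zeta,\xi)$ along it with $\zeta_0=\xi_0$ and $(\zeta_k,\xi_k)\in T\tilde Y$. We have $|\zeta_j-\xi_0|\le k\max_l|\zeta_l-\zeta_{l-1}|$. So (3.6) shows that this chord too is $K^4$-non-degenerate for large $k$.

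In both cases, Proposition 3.3 gives $b^k_{cK^{-32}}(\tilde Y)\ge|X|/2$. By the choice of $\nu$, this implies the assertion for large $k$. ∎

To prove the theorem, start from $Y_0=L_0\times L_0$ in case (i), and from $Y_0=\Delta$ in case (ii). Both are anchored. Apply Proposition 3.5 repeatedly, with $\eta=1/m$ at the $m$-th step, to obtain $Y_m$ and $k_1<k_2<\cdots$.

Take the generating Hamiltonians so small that their compositions converge in $C^\infty$ and the limit $Y$ is as close to $Y_0$ as required. We also arrange that the composition of all perturbations after the $m$-th has Hofer norm less than $2^{-k_m/m}/8$.

Put $\epsilon_{k_m}=2^{-k_m/m}/2$, and $\epsilon_k=1$ for all other $k$. This sequence is subexponential. By (B2), applied in both arguments in case (i), and by conjugation invariance of the Hofer norm,
$$b^{k_m}_{\epsilon_{k_m}}(Y)\ge2^{(h_\mu-1/m)k_m}.$$
This proves (i), and also (ii) with $\psi=\chi^{-1}$. ∎

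### 3.5. Proof of Theorem 2.2

Choose $k_j\to\infty$ with $\epsilon_{k_j}=2^{-\lambda_jk_j}$ and $\lambda_j\to\infty$. Set
$$r_j=2^{-\lambda_j^{1/3}k_j},\qquad a_j=2^{-\lambda_j^{2/3}k_j}.$$
Passing to a subsequence, we may assume that $\sum r_j^{1/2}$ is small and $k_ja_j<1$.

Take a Darboux chart in $\mathbb C^n$ in which $L=\mathbb R^n$. For every $j$, place $\lceil r_j^{-1/2}\rceil$ balls of radius $r_j$ with centers on a segment in $L$, all of the balls being disjoint. On such a ball, with center $z_0$, let
$$H(z)=a_jr_j^2\,f\big(|z-z_0|^2/r_j^2\big),$$
where $f$ vanishes on $[1/2,\infty)$ and $f'(0)=1/2$. Set $H=0$ elsewhere.

Since $a_jr_j^{-m}\to0$ for every $m$, the function $H$ is smooth. Every non-constant orbit lies on a sphere on which the time-one map $\varphi$ is a rotation. Thus every ergodic measure has zero entropy, and $h_{\rm top}(\varphi)=0$.

At a center, $D\varphi$ is multiplication by $e^{\pm ia_j}$. With $k=k_j$, we get
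$$|\xi_k-e^{\pm ika_j}\xi_0|\le k\|\mathcal D\xi\|.$$
If $\xi_0$ and $\xi_k$ are real, then $\sin(ka_j)|\xi_0|\le k\|\mathcal D\xi\|$. So the center is a $(C/a_j)$-non-degenerate $k_j$-chord from $L$ to $L$. The same computation, with $|1-e^{ika_j}|$ in place of the sine, applies to the chord $(z_0,z_0)$ of $\mathrm{id}\times\varphi$ from $\Delta$ to $\Delta$.

For large $j$ we have $ca_j^8>\epsilon_{k_j}$. By Proposition 3.3, both $b_{\epsilon_{k_j}}(L,\varphi^{k_j}(L))$ and $b_{\epsilon_{k_j}}(\varphi^{k_j})$ are at least $r_j^{-1/2}/2$. This is superexponential in $k_j$. ∎

### 3.6. Proof of Theorem 2.7

We place a chaotic flow over a degenerate critical point on the zero energy level. On every other level, orbits will spend only a small fraction of their time near it. A perturbation which is small in the Hofer norm then freezes the zero level.

Work in a product of small Darboux balls $D\times D'\subset\mathbb R^2\times\mathbb R^{2n-2}$. Fix $G\in C_c^\infty(D')$ whose flow $g^t$ has entropy $h_0>0$ on the level $\{G=1\}$. Such a $G$ exists because $2n-2\ge4$. Indeed, let $R_\theta$ be a periodic Hamiltonian on $\mathbb R^{2n-4}$ whose time-one map has a horseshoe. On $T^*S^1\times\mathbb R^{2n-4}$, with coordinates $(\theta,I)$ on $T^*S^1$, cut off $1+I+R_\theta$ outside a neighborhood of the suspended horseshoe in its level $1$. Then embed and rescale. Choose $\Lambda>0$ with $\|Dg^t\|\le2^{\Lambda|t|}$.

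**Step 1: the planar flow.** Take an annulus in $D$ with symplectic coordinates $(x,y)\in\mathbb R/\ell\mathbb Z\times[-y_0,y_0]$. Let $q(x)\ge0$ be smooth, equal to $x^2$ on a small interval $[-x_0,x_0]$, and zero on an arc $J$ disjoint from that interval. Let $F_0\in C_c^\infty(D)$ be equal to $y^3+q(x)y$ on the annulus.

Set $P(x,y)=\alpha(x)\beta(y)$, where:

* $\alpha$ is supported in $(-x_0,x_0)$, satisfies $|\alpha|\le2$, and equals $1+x$ near $0$;
* $\beta$ is supported in $(-2y_1,2y_1)$, satisfies $0\le\beta\le1$, and equals $1$ on $[-y_1,y_1]$.

The small parameter $y_1$ will be chosen later. Put $f_\sigma=F_0+\sigma P$.

**Lemma 3.6.** *There is $C_0$, independent of $y_1$, such that the following holds for small $y_1$ and $|\sigma|\le\sigma_0(y_1)$. During a time interval of length $t$, an orbit of $f_\sigma$ of energy $e\ne0$ spends time at most $C_0(y_1^{1/6}t+|e|^{-1/2})$ in $\operatorname{supp}P$.*

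*Proof.* Take $\sigma_0\le y_1^3/4$ so small that $|\sigma\partial_yP|\le y^2$. Then $\partial_yf_\sigma\ge2y^2+q(x)$ on the annulus.

An orbit meeting $\operatorname{supp}P$ has $|e|\le Cy_1$, so its level in the annulus is a graph $y=y(x)$ over the circle. This level contains no critical point. Indeed, the only candidate with non-zero energy is $(0,0)$, where $f_\sigma=\partial_xf_\sigma=\sigma$. Thus the level is a closed orbit, with time element $dx/\partial_yf_\sigma$.

Over $J$ we have $y^3=e$. Hence the period is at least $c|e|^{-2/3}$.

One passage over $[-x_0,x_0]$ takes time at most $\int dx/(x^2+y^2)$. The part $|x|\ge|e|^{1/2}$ contributes at most $2|e|^{-1/2}$. On the remaining part $\alpha=1+x$, and
$$|e-\sigma(1+x)|=\big|y(x^2+y^2)+\sigma\alpha(\beta-1)\big|\le2(x^2+y^2)^{3/2}.$$
So this part contributes at most
$$2\int_{|x|\le|e|^{1/2}}|e-\sigma(1+x)|^{-2/3}\,dx.$$
If $|\sigma|\le|e|/4$, the integrand is at most $C|e|^{-2/3}$. Otherwise, it is at most $C|e|^{-2/3}|x-x_*|^{-2/3}$ for some $x_*$. In both cases the integral is at most $C|e|^{-1/2}$.

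There are at most $2+Ct|e|^{2/3}$ passages in time $t$, and the lemma follows. ∎

**Step 2: the Hamiltonian.** Let $v$ be a smooth function supported in $(1/2,3/2)$, with $v(1)=0$, $v'(1)=1$ and $|v'|\le1$. Note that $\sup|v|$ can be taken arbitrarily small. Writing $m$ for the value of $G$, define
$$F(w,m)=\lambda mF_0(w)+v(m)P(w),\qquad H(w,z)=F(w,G(z)).$$
Then $H$ is compactly supported in $D\times D'$, and $G$ is a first integral of its flow. If $f_m^t$ denotes the flow of $F(\cdot,m)$, then
$$\varphi^t(w,z)=\big(f_m^t(w),g^\tau(z)\big),\qquad m=G(z),\qquad\tau=\int_0^t\partial_mF\big(f^{t'}_m(w),m\big)\,dt'.$$

At $w=(0,0)$ and $m=1$ we have $d_wF=0$ and $\partial_mF=1$. So $\varphi^t$ restricts to $g^t$ on $\{(0,0)\}\times\{G=1\}$, and $h_{\rm top}(\varphi)\ge h_0$.

Put $\gamma=\delta h_0/4n$. Choose $\lambda>0$, then $y_1$, and then $\sup|v|$ so small that, for $m$ in the range of $G$,
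$$\lambda\max|F_0|\le\frac\gamma\Lambda,\qquad2C_0y_1^{1/6}\le\frac\gamma\Lambda,\qquad|v|\le\frac{\lambda\sigma_0}2,\qquad\|D_w^2F\|\le\frac\gamma2.$$
By Gronwall's inequality, the derivatives of $f^t_m(w)$ and of $\tau$ with respect to $(w,m)$ are at most $C(1+t)^22^{\gamma t}$ for $t\ge0$.

Next, $\partial_mF=\lambda F_0+v'(m)P$. When $v'(m)\ne0$, we have $F(\cdot,m)=\lambda mf_\sigma$ with $|\sigma|\le\sigma_0$. Lemma 3.6 therefore shows that, on the level $H=E\ne0$,
$$|\tau|\le\frac{2\gamma t}{\Lambda}+C|E|^{-1/2}.$$
Consequently, on this level,
$$\|D\varphi^t\|\le C(1+t)^2\,2^{2\gamma t+C|E|^{-1/2}}.\tag{3.7}$$

**Step 3: freezing the zero level.** Put $\kappa=k^{-3/2}$. Choose a smooth function $\Theta$ which vanishes on $[-\kappa,\kappa]$ and satisfies
$$0\le\Theta'\le1,\qquad|\Theta''|\le C/\kappa,\qquad|\Theta(E)-E|\le2\kappa.$$
Let $\psi_k$ be the time-$k$ map of $\Theta\circ H$. Explicitly, $\psi_k(p)=\varphi^{k\Theta'(H(p))}(p)$.

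This map is the identity on $\{|H|\le\kappa\}$, and $\kappa^{-1/2}=o(k)$. So (3.7) gives
$$\sup\|D\psi_k\|\le2^{2\gamma k+o(k)}.$$
Moreover, $\|\psi_k\varphi^{-k}\|_H\le4k\kappa\to0$.

For fixed $L$ and $\epsilon$, Crofton's inequality gives $b_{\epsilon/2}(L,\tilde L)\le C\operatorname{vol}(\tilde L)$ for all $\tilde L$ Hamiltonian isotopic to $L$; see [CGG2, Sect. 3.2]. Together with (B2), this yields, for large $k$,
$$b_\epsilon\big(L,\varphi^k(L')\big)\le b_{\epsilon/2}\big(L,\psi_k(L')\big)\le C\operatorname{vol}\big(\psi_k(L')\big)\le2^{2n\gamma k+o(k)}.$$
Hence $\hbar(\varphi;L,L')\le2n\gamma$. The same argument applied to the graph of $\psi_k$ gives $\hbar(\varphi)\le4n\gamma$. Both numbers are at most $\delta h_0\le\delta h_{\rm top}(\varphi)$. ∎

## References

[As] M. Asaoka, Abundance of fast growth of the number of periodic points in 2-dimensional area-preserving dynamics, *Comm. Math. Phys.* 356 (2017).

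[BPPPSS] L. Buhovsky, J. Payette, I. Polterovich, L. Polterovich, E. Shelukhin, V. Stojisavljević, Coarse nodal count and topological persistence, arXiv:2206.06347.

[Bu] D. Burguet, A proof of Yomdin–Gromov's algebraic lemma, *Israel J. Math.* 168 (2008).

[Ci] E. Çineli, A generalized pseudo-rotation with positive topological entropy, arXiv:2310.14761.

[CGG1] E. Çineli, V. L. Ginzburg, B. Z. Gürel, Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective, arXiv:2111.03983.

[CGG2] E. Çineli, V. L. Ginzburg, B. Z. Gürel, On the growth of the Floer barcode, arXiv:2207.03613.

[CGG3] E. Çineli, V. L. Ginzburg, B. Z. Gürel, From barcode entropy to metric entropy, arXiv:2507.13215.

[CGGM] E. Çineli, V. L. Ginzburg, B. Z. Gürel, M. Mazzucchelli, Topics in symplectic dynamics: barcode entropy, arXiv:2605.25965.

[GG] V. L. Ginzburg, B. Z. Gürel, Hyperbolic fixed points and periodic orbits of Hamiltonian diffeomorphisms, *Duke Math. J.* 163 (2014).

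[Gr] M. Gromov, Entropy, homology and semialgebraic geometry, *Astérisque* 145–146 (1987).

[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, AMS, 2012.

[Me] M. Meiwes, On the barcode entropy of Lagrangian submanifolds, arXiv:2401.07034.

[Ne] S. Newhouse, Continuity properties of entropy, *Ann. of Math.* 129 (1989).

[Us] M. Usher, Hofer's metrics and boundary depth, *Ann. Sci. Éc. Norm. Supér.* 46 (2013).

[UZ] M. Usher, J. Zhang, Persistent homology and Floer–Novikov theory, *Geom. Topol.* 20 (2016).

[Yo] Y. Yomdin, Volume growth and entropy, and its addendum, $C^k$-resolution of semialgebraic mappings, *Israel J. Math.* 57 (1987).
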